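\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\hypersetup{colorlinks=true}
\numberwithin{equation}{section}

\newcommand{\MM}{\mathbb{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\acleq}{\operatorname{acl}^{\mathrm{eq}}}
\newcommand{\dcleq}{\operatorname{dcl}^{\mathrm{eq}}}
\newcommand{\ind}{\mathrel{\downarrow}}

\newenvironment{enumerate-(a)}{\begin{enumerate}[label={\upshape (\alph*)}, leftmargin=2pc]}{\end{enumerate}}
\newenvironment{enumerate-(i)}{\begin{enumerate}[label={\upshape (\roman*)}, leftmargin=2pc]}{\end{enumerate}}
\newenvironment{enumerate-(1)}{\begin{enumerate}[label={\upshape (\arabic*)}, leftmargin=2pc]}{\end{enumerate}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
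\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{An \( \omega \)-categorical pseudospace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a negative answer to the question whether every \( \omega \)-categorical stable theory is CM-trivial, by constructing an \( \omega \)-categorical stable geometry of points, lines and planes which is \( 2 \)-ample. The construction depends on a real parameter, and a rational value of it yields an \( \omega \)-categorical supersimple theory of finite \( \mathrm{SU} \)-rank which is not CM-trivial either. The main ingredient is a predimension in which the incidence between a point and a plane has a small cost that is refunded by the lines lying between them. This predimension is not submodular, but we show that it becomes so on a suitable lattice of subsets, and that this is enough to bound the size of closures.
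\end{abstract}

\maketitle

\section{Introduction}

\emph{All theories below are complete and in a countable language. Canonical bases are computed in \( T^{\mathrm{eq}} \), and \( \ind \) denotes forking independence.}%
\footnote{We only deal with stable and supersimple theories. Both kinds eliminate hyperimaginaries (see~\cite{BPW01} for the supersimple case), so that imaginaries are enough.}

A recurring theme of geometric stability theory is that \( \omega \)-categoricity limits the complexity of forking. It goes back to Lachlan~\cite{La74}, who conjectured that every \( \omega \)-categorical stable theory is \( \omega \)-stable, and showed that a counterexample would have to interpret a \emph{pseudoplane}, that is, an incidence system which behaves like the points and lines of an infinite plane. In the superstable case no such system exists.

\begin{theorem}[Lachlan~\cite{La74}, Cherlin--Harrington--Lachlan~\cite{CHL85}] \label{thm:CHL}
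Every \( \omega \)-categorical superstable theory is \( \omega \)-stable, has finite Morley rank, and is one-based.
\end{theorem}

Hrushovski refuted Lachlan's conjecture by building an \( \omega \)-categorical stable pseudoplane~\cite{Hr88} (see also~\cite{Wa94}). Later he adapted the method to get \( \omega \)-categorical supersimple theories which are not one-based~\cite{Hr97} (see also~\cite{Ev02}). These examples, however, go only one step beyond one-basedness: they all have the following property, which was isolated in~\cite{Hr93}.

\begin{defin} \label{def:CM}
A stable or supersimple theory is \emph{CM-trivial} if for every tuple \( c \) and all \( \acleq \)-closed sets \( A \subseteq B \) with \( \acleq(cA) \cap B = A \) we have
\[
\Cb(c/A) \subseteq \acleq(\Cb(c/B)).
\]
\end{defin}

Just as one-basedness rules out configurations of points and lines, CM-triviality rules out configurations of points, lines and planes, or \emph{pseudospaces}. The two properties are the first two levels of the \emph{ample hierarchy} of Pillay and Evans~\cite{Pi00,Ev03}, of which we only need the second one.

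\begin{defin} \label{def:ample}
A stable or supersimple theory is \emph{\( 2 \)-ample} if, possibly after naming parameters, there are tuples \( a,b,c \) such that
\begin{enumerate-(i)}
\item \label{ample1} \( \acleq(a) \cap \acleq(b) = \acleq(\emptyset) \);
\item \label{ample2} \( \acleq(ab) \cap \acleq(ac) = \acleq(a) \);
\item \label{ample3} \( a \ind_b c \);
\item \label{ample4} \( \tp(a/c) \) forks over \( \emptyset \).
\end{enumerate-(i)}
\end{defin}

\begin{remark} \label{rmk:ample}
A \( 2 \)-ample theory is not CM-trivial. We spell this out when no parameters are named, as will be the case below. By~\ref{ample2}, Definition~\ref{def:CM} applies to \( c \), \( A = \acleq(a) \) and \( B = \acleq(ab) \). Since \( \Cb(c/B) \subseteq \acleq(b) \) by~\ref{ample3}, CM-triviality would give \( \Cb(c/A) \subseteq \acleq(a) \cap \acleq(b) \), which is impossible by~\ref{ample1} and~\ref{ample4}.
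\end{remark}

Infinite stable fields are \( 2 \)-ample, and by now many other examples are available: the free pseudospace of Baudisch and Pillay~\cite{BP00}, its higher dimensional versions~\cite{BMPZ14,Te14}, Evans' reducts of trivial theories~\cite{Ev03}, and the building-like geometries of M\"uller and Tent~\cite{MT19}. None of them is \( \omega \)-categorical. Conversely, as far as we know every \( \omega \)-categorical stable or supersimple theory found so far is CM-trivial, and the following has remained open since Hrushovski's constructions.

\begin{question} \label{ques:stable}
Is every \( \omega \)-categorical stable theory CM-trivial?
\end{question}

The same can be asked of the other class in which Theorem~\ref{thm:CHL} fails.

\begin{question} \label{ques:simple}
Is every \( \omega \)-categorical supersimple theory CM-trivial?
\end{question}

A positive answer would have rescued a substantial part of Theorem~\ref{thm:CHL}. For instance, Evans and Wagner~\cite{EW00} proved that an \( \omega \)-categorical supersimple theory has finite \( \mathrm{SU} \)-rank \emph{provided that it is CM-trivial}; see~\cite{Pa12} for another result under this hypothesis. We show that both questions have a negative answer.

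\begin{theorem} \label{thm:main}
In a finite relational language there are
\begin{enumerate-(1)}
\item \label{main1} an \( \omega \)-categorical stable theory which is \( 2 \)-ample;
\item \label{main2} an \( \omega \)-categorical supersimple theory of finite \( \mathrm{SU} \)-rank which is \( 2 \)-ample.
\end{enumerate-(1)}
In particular, neither of them is CM-trivial.
\end{theorem}

Table~\ref{tab:summary} places this result among the earlier ones.

\begin{table}[h!]
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|c|}
\hline
\emph{\( \omega \)-categorical and} & \textbf{superstable} & \textbf{stable} & \textbf{supersimple} \\
\hline
\emph{Always one-based?} & Yes \( ({}^*) \) & No \( ({}^\dagger) \) & No \( ({}^\dagger) \) \\
\hline
\emph{Always CM-trivial?} & Yes \( ({}^*) \) & No & No \\
\hline
\end{tabular}

\medskip

\caption{The geometry of forking in \( \omega \)-categorical theories. The symbol \( ({}^*) \) refers to Theorem~\ref{thm:CHL} and \( ({}^\dagger) \) to~\cite{Hr88,Hr97}; the two unmarked entries are Theorem~\ref{thm:main}.}
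\label{tab:summary}
\end{center}
\end{table}

Our general scheme is that of~\cite{Hr88,Hr97}: one amalgamates finite structures whose predimension is bounded from below by a slowly growing function of their size. The obstacle is that in a pseudospace a point on a line lies in every plane through that line. Thus amalgamation creates new incidences, which have to be free of charge when the line is present and have to cost something when it is not. This leads to a predimension with a correction term counting flags. A term of this kind, and the need to restrict submodularity to suitably closed sets, already appear in~\cite{MT19}. What makes the approach compatible with \( \omega \)-categoricity is that we give the point-plane incidences a very small weight. Then all correction terms can be absorbed using the sparsity of the remaining incidences, and in Section~\ref{sec:predim} we obtain a submodular inequality with an explicit gap (Theorem~\ref{thm:submod}).

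In Section~\ref{sec:generic} we build the generic structures and show that they are \( \omega \)-categorical; the control function and the choice of the irrational parameter follow~\cite{Hr88}. Section~\ref{sec:stability} proves stability and supersimplicity, adapting to our predimension the arguments of~\cite{Hr88,Wa94,BS96} and of~\cite{Hr97,Ev02}, respectively. Ampleness is verified in Section~\ref{sec:ample}, and Section~\ref{sec:open} collects some open problems.

\section{A predimension for points, lines and planes} \label{sec:predim}

\subsection{Sparse spaces}

Our language consists of three unary predicates and a binary relation \( < \).

\begin{defin}
A \emph{space} is a set partitioned into \emph{points}, \emph{lines} and \emph{planes}, together with a transitive relation \( < \) such that \( x < y \) can hold only if \( (x,y) \) is a point-line, a line-plane, or a point-plane pair. An \emph{edge} is a comparable pair containing a line, and its two members are \emph{neighbours} of each other. A \emph{long pair} is a comparable point-plane pair. A \emph{flag} is a chain \( a < b < c \).
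\end{defin}

Subsets of a space carry the induced structure. We write \( \deg(z/Z) \) for the number of neighbours of \( z \) in \( Z \). The \emph{weight} \( \wt(z) \) is \( 5 \) if \( z \) is a line, and \( 3 \) otherwise. For a finite set \( X \), let \( \wt(X) \) be the sum of the weights of its elements, let \( e(X) \) be the number of its edges, and put
\[
\sigma(X) = (\text{number of flags in } X) - (\text{number of long pairs in } X).
\]
Notice that all these notions are symmetric in points and planes.

\begin{defin}
A space is \emph{sparse} if \( \delta^*(Z) = \wt(Z) - \frac{7}{4} e(Z) \) is nonnegative for each of its finite subsets \( Z \).
\end{defin}

\begin{lemma} \label{lem:count}
In a sparse space the following hold.
\begin{enumerate-(a)}
\item \label{count-a} \( e(Z) \leq 3|Z| \) for every finite \( Z \).
\item \label{count-b} Let \( S \) be a finite set of lines and \( R \) be a finite set of planes (or of points). Then \( \sum_{c \in R} (\deg(c/S) - 1) \leq 10 |S| \).
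\item \label{count-c} Two distinct lines lie in at most \( 20 \) common planes.
\end{enumerate-(a)}
\end{lemma}

\begin{proof}
For~\ref{count-a}, use \( e(Z) \leq \frac{4}{7} \cdot 5 |Z| \). In~\ref{count-b} we may discard those \( c \) for which \( \deg(c/S) \leq 1 \). Sparsity of \( S \cup R \) says that \( \sum_{c \in R} \left( \frac{7}{4} \deg(c/S) - 3 \right) \leq 5|S| \), and \( \frac{7}{4} k - 3 \geq \frac{1}{2}(k-1) \) for all \( k \geq 2 \). Part~\ref{count-c} is the case \( |S| = 2 \) of~\ref{count-b}.
\end{proof}

From now on we fix a real number \( \tau \in \left[ \frac{1}{100}, \frac{1}{99} \right] \). The \emph{predimension} of a finite space \( X \) is
\begin{equation} \label{eq:delta}
\delta(X) = \wt(X) - \tau \left( 200 \, e(X) - \sigma(X) \right).
\end{equation}
Thus an edge costs about \( 2 \), a long pair costs \( \tau \), and each flag refunds \( \tau \).

\begin{example} \label{xmp:hidden}
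Take a line with \( n \) points on it and \( n \) planes through it. This space is sparse and its predimension is about \( 2n + 5 \). If the line is removed, the predimension drops to \( 6n - \tau n^2 \). Hence \( \delta \) is not submodular, and it cannot be bounded from below on arbitrary subsets.
\end{example}

The next lemma shows that lines with many neighbours are the only source of trouble.

\begin{lemma} \label{lem:step}
Let \( Z \cup \{ z \} \) be a finite sparse space with \( z \notin Z \). If \( z \) is a line, assume that \( \deg(z/Z) \leq 4 \). Then
\[
\delta(Z \cup \{ z \}) - \delta(Z) \leq \wt(z) - \tfrac{19}{10} \deg(z/Z).
\]
\end{lemma}

\begin{proof}
Since \( 190 \tau \geq \frac{19}{10} \), it is enough to check that adding \( z \) increases \( \sigma \) by at most \( 10 \deg(z/Z) \). If \( z \) is a line having \( p \) points and \( q \) planes as neighbours in \( Z \), then \( \sigma \) increases by \( pq \), and \( pq \leq p+q \) because \( p + q \leq 4 \). If \( z \) is a point and \( S \) is the set of its neighbours in \( Z \), then by transitivity \( \sigma \) increases by \( \sum_c (\deg(c/S) - 1) \), where \( c \) ranges over the planes of \( Z \) above \( z \). This is at most \( 10|S| \) by Lemma~\ref{lem:count}\ref{count-b}. The case of a plane is symmetric.
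\end{proof}

\subsection{Full sets and submodularity}

\begin{defin}
Let \( D \) be a space and \( Z \subseteq D \). An element \( z \in D \) is \emph{determined} by \( Z \) if it is a line with \( \deg(z/Z) \geq 3 \), or a point or plane with \( \deg(z/Z) \geq 2 \). The set \( Z \) is \emph{full} (in \( D \)) if it contains all elements determined by it. We denote by \( \langle Z \rangle \) the smallest full subset of \( D \) containing \( Z \).
\end{defin}

Intersections of full sets are full, and a full subset of a full subset is full. \emph{Until the end of this section we work in a sparse space \( D \) in which \( \langle Z \rangle \) is finite whenever \( Z \) is, and all subsets of \( D \) under consideration are finite.}

\begin{lemma} \label{lem:fill}
If every line outside \( Z \) has at most \( 4 \) neighbours in \( Z \), then
\[
\delta(\langle Z \rangle) \leq \delta(Z) - \tfrac{7}{10} \left| \langle Z \rangle \setminus Z \right|.
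\]
\end{lemma}

\begin{proof}
Pass from \( Z \) to \( \langle Z \rangle \) by adding determined elements one at a time, always choosing a line if one is available. Adding a line does not affect the degree of other lines. A point or a plane is added only when all lines outside the current set have at most \( 2 \) neighbours in it, and afterwards they have at most \( 3 \). Therefore Lemma~\ref{lem:step} applies at every step. It shows that \( \delta \) decreases by at least \( 3 \cdot \frac{19}{10} - 5 = \frac{7}{10} \) when a line is added, and by at least \( 2 \cdot \frac{19}{10} - 3 = \frac{8}{10} \) otherwise.
\end{proof}

Given \( X,Y \subseteq D \), call an edge, a long pair or a flag of \( X \cup Y \) \emph{mixed} if it is contained neither in \( X \) nor in \( Y \). We say that \( X \) and \( Y \) are \emph{free} if there are no mixed edges, and for each mixed long pair \( a < c \) there is a line \( b \in X \cap Y \) with \( a < b < c \). In this case the structure on \( X \cup Y \) is determined by the ones on \( X \) and on \( Y \).

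The following is the main technical result of the paper.

\begin{theorem} \label{thm:submod}
Let \( X,Y \subseteq D \) be full. Then
\begin{equation} \label{eq:submod}
\delta(\langle X \cup Y \rangle) \leq \delta(X) + \delta(Y) - \delta(X \cap Y).
\end{equation}
Moreover:
\begin{enumerate-(1)}
\item \label{submod1} if \( X \) and \( Y \) are free, then \( \delta(X \cup Y) \) equals the right-hand side of~\eqref{eq:submod};
\item \label{submod2} unless \( X \) and \( Y \) are free and \( X \cup Y \) is full, the two sides of~\eqref{eq:submod} differ by at least \( \tau \).
\end{enumerate-(1)}
\end{theorem}

\begin{proof}
Let \( m \) be the number of mixed edges. Let \( n_k \) be the number of mixed long pairs having exactly \( k \) lines of \( X \cup Y \) between their members, and let \( h \) be the number of mixed flags whose long pair is not mixed. Then
\begin{equation} \label{eq:mixed}
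\delta(X) + \delta(Y) - \delta(X \cap Y) - \delta(X \cup Y) = \tau \Big( 200 m - h - \sum_k (k-1) n_k \Big).
\end{equation}

\begin{claim} \label{claim:h}
\( h \leq m \).
\end{claim}

\begin{proof}[Proof of the claim]
Let \( a < b < c \) be a flag counted by \( h \), say with \( a,c \in X \). Then \( b \in Y \setminus X \), and at least one of \( a,c \) is not in \( Y \), so \( b \) belongs to a mixed edge. Since \( X \) is full and \( b \notin X \), the elements \( a \) and \( c \) are the only neighbours of \( b \) in \( X \). Symmetrically, if \( a,c \in Y \) then \( b \in X \setminus Y \) belongs to a mixed edge, and \( a,c \) are its only neighbours in \( Y \). Thus a flag counted by \( h \) is determined by its line, and there are at most \( m \) possible lines.
\end{proof}

\begin{claim} \label{claim:n}
\( n_k = 0 \) for \( k \geq 3 \), and \( n_2 \leq 60 m \).
\end{claim}

\begin{proof}[Proof of the claim]
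Consider first the mixed long pairs \( a < c \) with \( a \in X \setminus Y \) and \( c \in Y \setminus X \). By fullness, \( a \) has at most one neighbour in \( Y \), call it \( b_a \), and \( c \) has at most one neighbour in \( X \), call it \( b_c \). Any line of \( X \cup Y \) between \( a \) and \( c \) is one of these. So there are at most two such lines, and if there are two then \( b_a \in Y \setminus X \) and \( b_c \in X \setminus Y \). In that case the edges \( a < b_a \) and \( b_c < c \) are mixed.

Let \( P \) and \( R \) be the sets of points and of planes, respectively, occurring in those pairs under consideration which have two lines in between, and let \( S = \{ b_c \mid c \in R \} \). Send each such pair \( a < c \) to the edge \( a < b_c \) of \( P \cup S \). If a pair \( a < c \) is sent to the edge \( a < b \), then \( c \) contains the two distinct lines \( b \) and \( b_a \). Hence this map is at most \( 20 \)-to-one by Lemma~\ref{lem:count}\ref{count-c}. By Lemma~\ref{lem:count}\ref{count-a}, the number of such pairs is at most
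\[
20 \, e(P \cup S) \leq 60 \, (|P| + |R|).
\]
Now \( |P| + |R| \) is at most the number of mixed edges containing a point of \( X \setminus Y \) or a plane of \( Y \setminus X \). Exchanging \( X \) and \( Y \) we bound the remaining pairs in terms of the remaining mixed edges, and the claim follows.
\end{proof}

By the two claims, the quantity in~\eqref{eq:mixed} equals \( \tau(200m - h - n_2 + n_0) \geq \tau (139 m + n_0) \), and it vanishes when \( m = n_0 = 0 \). If \( m = 0 \), a line of \( X \cup Y \) between the members of a mixed long pair necessarily lies in \( X \cap Y \); so \( m = n_0 = 0 \) holds exactly when \( X \) and \( Y \) are free. Therefore~\eqref{eq:mixed} is \( 0 \) in the free case, and at least \( \tau \) otherwise. Finally, a line outside \( X \cup Y \) has at most \( 2 \) neighbours in each of \( X \) and \( Y \). We conclude by applying Lemma~\ref{lem:fill} to \( X \cup Y \), since \( \frac{7}{10} > \tau \).
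\end{proof}

\subsection{Strong subsets}

\begin{defin}
A finite set \( A \subseteq D \) is \emph{strong} in \( D \), in symbols \( A \leq D \), if it is full and \( \delta(X) > \delta(A) \) for every finite full \( X \) with \( A \subsetneq X \subseteq D \).
\end{defin}

\begin{lemma} \label{lem:strong}
\begin{enumerate-(a)}
\item \label{strong-a} If \( A \leq D \) and \( X \subseteq D \) is full, then \( A \cap X \leq X \). In particular, \( \delta(A \cap X) < \delta(X) \) unless \( X \subseteq A \).
\item \label{strong-b} If \( A \leq B \leq D \), then \( A \leq D \).
\end{enumerate-(a)}
\end{lemma}

\begin{proof}
For~\ref{strong-a}, let \( Y \) be full with \( A \cap X \subsetneq Y \subseteq X \). Then \( A \cap Y = A \cap X \), and by~\eqref{eq:submod}
\[
\delta(Y) - \delta(A \cap Y) \geq \delta(\langle A \cup Y \rangle) - \delta(A) > 0.
\]
For~\ref{strong-b}, let \( X \supsetneq A \) be full in \( D \). By~\ref{strong-a} and \( A \leq B \) we have \( \delta(X) \geq \delta(X \cap B) \geq \delta(A) \). The first inequality is strict if \( X \not\subseteq B \), and the second one is strict otherwise.
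\end{proof}

\section{The generic spaces} \label{sec:generic}

\subsection{The control function}

For \( n \geq 1 \), let \( \varepsilon(n) \) be the least positive number of the form \( u - \tau v \) with \( u,v \in \mathbb{Z} \) and \( 1 \leq u \leq 5n \). The function \( \varepsilon \) is nonincreasing and bounded by \( 1 \). By~\eqref{eq:delta}, for finite spaces \( Y \subsetneq X \)
\begin{equation} \label{eq:gap}
\text{if } \delta(X) > \delta(Y), \text{ then } \delta(X) \geq \delta(Y) + \varepsilon(|X|).
\end{equation}
Set \( f(0) = 0 \) and
\[
f(n) = \sum_{j=0}^{\lceil \log_3 n \rceil} \varepsilon(3^j)
\]
for \( n \geq 1 \). Then \( f \) is nondecreasing, \( 0 < f(1) \leq f(3) \leq 2 \), and
\begin{equation} \label{eq:f}
f(n) \leq f(\lceil n/3 \rceil) + \varepsilon(n).
\end{equation}
We call \( \tau \) \emph{good} if \( f \) is unbounded.

\begin{lemma} \label{lem:good}
The number \( \frac{1}{100} \) is good, and so are some irrational \( \tau \in \left[ \frac{1}{100}, \frac{1}{99} \right] \).
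\end{lemma}

\begin{proof}
If \( \tau = \frac{1}{100} \), then \( \varepsilon \) is constantly \( \frac{1}{100} \). For the second part, fix \( k \geq 1 \) and a rational \( \tau_0 \) with denominator \( s \) in the interior of the interval, and let \( n = 3^{2sk} \). Suppose that \( \tau_0 < \tau < \tau_0 + \frac{1}{1000 s n} \), and let \( u - \tau v > 0 \) with \( 1 \leq u \leq 5n \). If \( v \leq 0 \), then \( u - \tau v \geq 1 \). Otherwise \( v < 500 n \) and \( u - \tau_0 v > 0 \), so
\[
u - \tau v \geq \frac{1}{s} - (\tau - \tau_0) v \geq \frac{1}{2s}.
\]
Hence \( \varepsilon(n) \geq \frac{1}{2s} \) and \( f(n) > k \). Thus for each \( k \) the set of \( \tau \) for which \( f \) exceeds \( k \) contains a dense open set, and by the Baire category theorem comeager many \( \tau \) are good.
\end{proof}

\emph{From this point on, \( \tau \) is good.}

\begin{defin}
A space is \emph{admissible} if it is sparse, each of its finite subsets is contained in a finite full subset, and \( \delta(X) \geq f(|X|) \) for every finite full subset \( X \). We let \( \K \) be the class of finite admissible spaces.
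\end{defin}

Full subsets of admissible spaces are admissible, and \( \emptyset \) is strong in every admissible space.

\begin{lemma} \label{lem:closure}
Let \( D \) be admissible and \( S \subseteq D \) be finite. Then \( \delta \) attains a minimum \( d(S) \leq 5|S| \) on the finite full supersets of \( S \), and there is a largest such superset \( \cl(S) \) on which it is attained. The set \( \cl(S) \) is the smallest strong subset of \( D \) containing \( S \), and its size is bounded by a function of \( |S| \) which does not depend on \( D \).
\end{lemma}

\begin{proof}
If \( X \) is finite and full and \( z \notin X \), then by Lemmas~\ref{lem:fill} and~\ref{lem:step}
\[
\delta(\langle X \cup \{ z \} \rangle) \leq \delta(X \cup \{ z \}) \leq \delta(X) + 5.
\]
Starting from \( \emptyset \) we get \( \delta(\langle S \rangle) \leq 5|S| \). Since \( f \) is unbounded, the finite full sets with predimension \( \leq 5|S| \) have bounded size, and hence only finitely many values of \( \delta \) occur among them. So the minimum exists, and there is a full superset \( X \) of \( S \) which is maximal among those attaining it. Clearly \( X \leq D \).

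If \( A \leq D \) contains \( S \) and \( X' \) is any full superset of \( S \) attaining the minimum, then \( \delta(A \cap X') \geq \delta(X') \), whence \( X' \subseteq A \) by Lemma~\ref{lem:strong}\ref{strong-a}. This shows both that \( X \) is the smallest strong superset of \( S \) and that it is the largest set attaining the minimum.
\end{proof}

The function \( d \) is monotone by definition, and it is submodular on \emph{all} finite sets by~\eqref{eq:submod}.

\subsection{Amalgamation}

Let \( B \) and \( C \) be finite spaces which intersect in a common substructure \( A \). Their \emph{free amalgam} \( B \oplus_A C \) has domain \( B \cup C \), and its order consists of the orders of \( B \) and of \( C \) together with all pairs \( a < c \) such that \( a < b < c \) for some line \( b \in A \). This is a space having \( B \) and \( C \) as substructures.

\begin{lemma} \label{lem:amalgam}
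Let \( B,C \) be finite sparse spaces such that \( A = B \cap C \) is full in \( B \) and \( A \leq C \), and let \( D = B \oplus_A C \). Then \( D \) is sparse, \( B \leq D \), and for every full \( X \) with \( B \subseteq X \subseteq D \)
\begin{equation} \label{eq:additive}
\delta(X) - \delta(B) = \delta(X \cap C) - \delta(A).
\end{equation}
\end{lemma}

\begin{proof}
We first show that \( \delta^*(Z) \geq \delta^*(A) \) whenever \( A \subseteq Z \subseteq C \). Let \( X = \langle Z \rangle \), computed in \( C \). Adding a determined element decreases \( \delta^* \), because \( 3 < 2 \cdot \frac{7}{4} \) and \( 5 < 3 \cdot \frac{7}{4} \); hence \( \delta^*(X) \leq \delta^*(Z) \). Now build \( X \) from \( A \) one element at a time, starting with all the lines. As \( A \) is full, each line has degree at most \( 2 \) when it is added. So by Lemma~\ref{lem:step} the increment of \( \delta \) at each step is at most that of \( \delta^* \), and therefore
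\[
\delta^*(Z) - \delta^*(A) \geq \delta^*(X) - \delta^*(A) \geq \delta(X) - \delta(A) \geq 0.
\]

Let now \( Z \subseteq D \) be arbitrary. Every edge of \( Z \) which is not contained in \( B \) is contained in \( Z \cap C \) and not in \( A \), so
\[
\delta^*(Z) - \delta^*(Z \cap B) \geq \delta^*(A \cup (Z \cap C)) - \delta^*(A) \geq 0.
\]
As \( B \) is sparse, so is \( D \).

All neighbours in \( B \) of an element of \( C \setminus A \) lie in \( A \), hence \( B \) is full in \( D \); likewise for \( C \). If \( X \supseteq B \) is full, then it is the union of the full sets \( B \) and \( X \cap C \), which are free and have intersection \( A \). Thus~\eqref{eq:additive} follows from Theorem~\ref{thm:submod}\ref{submod1}, and together with \( A \leq C \) it gives \( B \leq D \).
\end{proof}

\begin{lemma} \label{lem:three}
If a finite sparse space \( D \) is the union of at most three strong subsets which belong to \( \K \), then \( D \in \K \).
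\end{lemma}

\begin{proof}
Let \( X \subseteq D \) be full, and let \( B \) be one of the given subsets with \( |X \cap B| \geq |X|/3 \). The set \( X \cap B \) is full in \( B \), so \( \delta(X \cap B) \geq f(|X \cap B|) \). If \( X \subseteq B \) we are done. Otherwise \( \delta(X) > \delta(X \cap B) \) by Lemma~\ref{lem:strong}\ref{strong-a}, and by~\eqref{eq:gap} and~\eqref{eq:f}
\[
\delta(X) \geq f(\lceil |X|/3 \rceil) + \varepsilon(|X|) \geq f(|X|). \qedhere
\]
\end{proof}

\begin{cor} \label{cor:AP}
If \( B,C \in \K \) and \( A = B \cap C \) is strong in both, then \( B \oplus_A C \in \K \) and \( B,C \leq B \oplus_A C \).
\end{cor}

By Corollary~\ref{cor:AP} and Lemma~\ref{lem:strong}\ref{strong-b}, the usual Fra\"iss\'e construction yields a countable space \( M_\tau \) which is the union of a \( \leq \)-chain of members of \( \K \) and has the following \emph{extension property}: if \( A \leq M_\tau \) and \( A \leq B \in \K \), then \( B \) embeds over \( A \) onto a strong subset of \( M_\tau \). The members of the chain are full in \( M_\tau \), so \( M_\tau \) is admissible. By back-and-forth, each isomorphism between strong subsets of \( M_\tau \) extends to an automorphism. We let \( T_\tau \) be the theory of \( M_\tau \).

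\begin{theorem} \label{thm:categorical}
The theory \( T_\tau \) is \( \omega \)-categorical.
\end{theorem}

\begin{proof}
The orbit of a tuple \( \bar a \) of \( M_\tau \) is determined by the isomorphism type of \( (\cl(\bar a), \bar a) \). By Lemma~\ref{lem:closure} there are only finitely many such types for each length of \( \bar a \), so the Ryll-Nardzewski theorem applies.
\end{proof}

\subsection{Canonical extensions}

We now move to a monster model \( \MM \) of \( T_\tau \). By Theorem~\ref{thm:categorical}, conditions such as \( y \in \cl(\bar x) \) and \( d(\bar x) = r \) are first-order, and every finite subset of \( \MM \) lies in an elementary submodel isomorphic to \( M_\tau \). Thus \( \MM \) is admissible and has the extension property, and isomorphisms between its strong subsets are elementary.

A set \( X \subseteq \MM \) is \emph{closed} if it contains \( \cl(S) \) for every finite \( S \subseteq X \). Finite closed sets are the same as strong sets, and elementary submodels are closed. A closed set \( X \) is full, so by Lemma~\ref{lem:closure} the closure of a finite \( S \subseteq X \) is the same whether computed in \( X \) or in \( \MM \). It follows that \emph{every isomorphism between closed sets is elementary}.

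\begin{prop} \label{prop:canonical}
Let \( A \subseteq B \) be finite closed sets. Then \( \tp(B/A) \) has an \( A \)-invariant global extension \( q \) such that, for every finite closed \( C \supseteq A \), the realizations of \( q \restriction C \) are precisely the copies \( B' \) of \( B \) over \( A \) for which \( B' \cup C \) is closed and equal to \( B' \oplus_A C \). In particular, \( B' \ind_A C \) for all such \( B' \) and \( C \).
\end{prop}

\begin{proof}
For each \( C \), such a \( B' \) exists by Corollary~\ref{cor:AP} and the extension property. Its type \( q_C \) over \( C \) does not depend on the choice of \( B' \), and it extends \( \tp(B/A) \) because \( B' \) is closed. If \( A \subseteq C_0 \subseteq C \) are closed, then
\[
B' \oplus_A C = (B' \oplus_A C_0) \oplus_{C_0} C,
\]
so that \( B' \cup C_0 \) is closed by Corollary~\ref{cor:AP}. Hence the types \( q_C \) cohere to a global type \( q \). An automorphism \( g \) fixing \( A \) pointwise sends \( q_C \) to \( q_{g(C)} \), so \( q \) is \( A \)-invariant, and consequently it does not fork over \( A \).
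\end{proof}

We call \( q \) the \emph{canonical extension} of \( \tp(B/A) \). Taking \( B = \cl(A \bar b) \) and dropping variables, we also get a canonical extension of \( \tp(\bar b/A) \) for any finite tuple \( \bar b \).

\begin{cor} \label{cor:dcl}
If \( A \) is finite and closed, then \( \acleq(A) = \dcleq(A) \).
\end{cor}

\begin{proof}
Write \( \xi \in \acleq(A) \) as \( g(\bar b) \), with \( \bar b \) a real tuple and \( g \) a \( \emptyset \)-definable function. The canonical extension of \( \tp(\bar b/A) \) contains \( g(\bar x) = \xi' \) for one of the finitely many \( A \)-conjugates \( \xi' \) of \( \xi \). By invariance \( \xi' \in \dcleq(A) \), and so \( \xi = \xi' \).
\end{proof}

\section{Stability and supersimplicity} \label{sec:stability}

For a finite tuple \( \bar a \) and a finite set \( A \), let \( d(\bar a/A) = d(\bar a A) - d(A) \). This quantity is nonnegative, and by submodularity it is nonincreasing in \( A \). For an arbitrary set \( B \), let \( d(\bar a/B) \) be the infimum of \( d(\bar a/A) \) over the finite \( A \subseteq B \). Then
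\begin{equation} \label{eq:add}
d(\bar a \bar b/B) = d(\bar a/B \bar b) + d(\bar b/B).
\end{equation}

\subsection{The irrational case}

\begin{theorem} \label{thm:stable}
If \( \tau \) is good and irrational, then \( T_\tau \) is stable.
\end{theorem}

\begin{proof}
Let \( N \) be a model and \( \bar a \) be a finite tuple. Choose an increasing sequence of finite closed sets \( A_n \subseteq N \) such that the numbers
\[
\eta_n = d(\bar a/A_n) - d(\bar a/N)
\]
are smaller than \( \tau \) and tend to \( 0 \), and let \( B_n = \cl(\bar a A_n) \). Replacing \( A_n \) with the finite closed set \( B_n \cap N \) does not change \( B_n \) and does not increase \( \eta_n \), so we may assume that \( B_n \cap N = A_n \). Let \( B = \bigcup_n B_n \).

\begin{claim} \label{claim:free}
If \( C \) is finite and closed and \( A_n \subseteq C \subseteq N \), then \( U = B_n \cup C \) is full, \( U = B_n \oplus_{A_n} C \), and \( \delta(U) - d(U) \leq \eta_n \).
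\end{claim}

\begin{proof}[Proof of the claim]
We have \( B_n \cap C = A_n \) and
\[
\delta(B_n) + \delta(C) - \delta(A_n) - d(U) = d(\bar a/A_n) - d(\bar a/C) \leq \eta_n < \tau.
\]
Since \( d(U) \leq \delta(\langle U \rangle) \), Theorem~\ref{thm:submod}\ref{submod2} shows that \( B_n \) and \( C \) are free and \( U \) is full. The inequality then follows from Theorem~\ref{thm:submod}\ref{submod1}.
\end{proof}

\begin{claim} \label{claim:closed}
\( B \cup N \) is closed.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose that \( S \subseteq B \cup N \) is finite and \( E = \cl(S) \) is not contained in \( B \cup N \). Let \( E' = E \cap (B \cup N) \). For every large enough \( n \) there is a set \( U = B_n \cup C \) as in Claim~\ref{claim:free} with \( U \cap E = E' \). In particular \( E' \) is a full superset of \( S \), so \( \delta(E') \geq \delta(E) \). Since \( \wt(E') \neq \wt(E) \) and \( \tau \) is irrational, the inequality is strict. By~\eqref{eq:submod},
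\[
d(U) \leq \delta(\langle U \cup E \rangle) \leq \delta(U) + \delta(E) - \delta(E').
\]
Hence \( \eta_n \geq \delta(E') - \delta(E) > 0 \) for all large \( n \), which is impossible.
\end{proof}

In this way we attach to each type \( \tp(\bar a/N) \) a sequence \( (A_n, \tp(\bar a/A_n))_{n < \omega} \). Suppose that \( \bar a \) and \( \bar a' \) receive the same sequence, and let \( B' \) be defined from \( \bar a' \) as \( B \) was from \( \bar a \). An automorphism over \( \bigcup_n A_n \) sending \( \bar a \) to \( \bar a' \) restricts to an isomorphism from \( B \) onto \( B' \). By Claim~\ref{claim:free}, the union of this map with the identity of \( N \) is an isomorphism from \( B \cup N \) onto \( B' \cup N \), and by Claim~\ref{claim:closed} it is elementary. Thus \( \tp(\bar a/N) = \tp(\bar a'/N) \). It follows that there are at most \( |N|^{\aleph_0} \) types over \( N \), so \( T_\tau \) is stable.
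\end{proof}

\subsection{The rational case}

In this subsection \( \tau = \frac{1}{100} \), so that all values of \( d \) are multiples of \( \frac{1}{100} \). We use the following criterion.

\begin{fact}[Kim--Pillay~\cite{KP97}] \label{fct:KP}
Suppose that an automorphism-invariant relation \( \bar a \ind^*_B C \) between finite tuples and pairs of small sets satisfies symmetry, transitivity, finite character, local character, extension, and the independence theorem over models. Then the theory is simple and \( \ind^* \) is forking independence.
\end{fact}

The independence theorem will be a consequence of the next lemma.

\begin{lemma} \label{lem:triangle}
Let \( D_{12}, D_{13}, D_{23} \in \K \) agree on their intersections. For \( \{ i,j,k \} = \{ 1,2,3 \} \) write \( D_{ji} = D_{ij} \) and \( D_i = D_{ij} \cap D_{ik} \), and let \( A = D_{12} \cap D_{13} \cap D_{23} \). Assume that for all \( i \neq j \) we have \( A \leq D_i \leq D_{ij} \), that \( D_{ij} \) is the closure of \( D_i \cup D_j \) in \( D_{ij} \), and that
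\[
\delta(D_{ij}) = \delta(D_i) + \delta(D_j) - \delta(A).
\]
Then there is \( D \in \K \) with domain \( D_{12} \cup D_{13} \cup D_{23} \) in which each \( D_{ij} \) is strong, and \( \delta(D) = \delta(D_1) + \delta(D_{23}) - \delta(A) \).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closure}, every full subset of \( D_{ij} \) containing \( D_i \cup D_j \) has predimension at least \( \delta(D_{ij}) \). So Theorem~\ref{thm:submod}\ref{submod2} shows that \( D_i \cup D_j \) is full in \( D_{ij} \) and equal to \( D_i \oplus_A D_j \). Let \( U = D_{12} \oplus_{D_1} D_{13} \), which belongs to \( \K \) by Corollary~\ref{cor:AP}.

\begin{claim} \label{claim:23}
The subset \( D_2 \cup D_3 \) of \( U \) is strong and equal to \( D_2 \oplus_A D_3 \).
\end{claim}

\begin{proof}[Proof of the claim]
Let \( X \supseteq D_2 \cup D_3 \) be full in \( U \), and let \( W = \langle X \cup D_{12} \rangle \). The full set \( W \cap D_{13} \) contains \( D_1 \cup D_3 \). Using~\eqref{eq:submod} and~\eqref{eq:additive} we get
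\begin{align*}
\delta(X) - \delta(X \cap D_{12}) &\geq \delta(W) - \delta(D_{12}) = \delta(W \cap D_{13}) - \delta(D_1) \\
&\geq \delta(D_{13}) - \delta(D_1) = \delta(D_3) - \delta(A).
\end{align*}
As \( D_2 \leq D_{12} \), it follows that \( \delta(X) \geq \delta(D_2) + \delta(D_3) - \delta(A) \), with equality only if \( X \cap D_{12} = D_2 \). By symmetry, equality also requires \( X \cap D_{13} = D_3 \), and hence \( X = D_2 \cup D_3 \). On the other hand, by~\eqref{eq:submod} equality does hold for \( X = \langle D_2 \cup D_3 \rangle \). Thus \( D_2 \cup D_3 \leq U \), and \( D_2, D_3 \) are free by Theorem~\ref{thm:submod}\ref{submod2}.
\end{proof}

We can therefore form \( D = D_{23} \oplus_{D_2 \cup D_3} U \). By Lemma~\ref{lem:amalgam}, \( D \) is sparse, \( D_{23} \leq D \), and
\[
\delta(D) - \delta(D_{23}) = \delta(U) - \delta(D_2 \cup D_3) = \delta(D_1) - \delta(A).
\]
The order of \( D \) is the transitive closure of the union of the orders of the three \( D_{ij} \), a description which is symmetric in the indices. Hence \( D_{12}, D_{13} \leq D \) as well, and \( D \in \K \) by Lemma~\ref{lem:three}.
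\end{proof}

\begin{theorem} \label{thm:simple}
If \( \tau = \frac{1}{100} \), then \( T_\tau \) is supersimple of finite \( \mathrm{SU} \)-rank.
\end{theorem}

\begin{proof}
Write \( \bar a \ind^*_B C \) if \( d(\bar a/BC) = d(\bar a/B) \). We check the hypotheses of Fact~\ref{fct:KP}. Invariance, transitivity and finite character are immediate, and symmetry follows from~\eqref{eq:add}. The infimum defining \( d(\bar a/B) \) is attained, which gives local character with a finite base.

For extension, let \( B \subseteq C \) and \( r = d(\bar a/B) \). We must show that \( \tp(\bar a/B) \) is consistent with the first-order conditions \( d(\bar x/S) \geq r \), for \( S \subseteq C \) finite. Given finite sets \( B_0 \subseteq B \) and \( S \subseteq C \), let \( \bar a' \) realize the canonical extension of \( \tp(\bar a/\cl(B_0)) \) over \( \cl(B_0 S) \). By~\eqref{eq:additive} we have \( d(\bar a'/B_0 S) = d(\bar a/B_0) \geq r \), so compactness applies.

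For the independence theorem, let \( N \) be a model and let \( B_2, B_3 \supseteq N \) be independent over \( N \) in the sense of \( \ind^* \). Let \( \bar a_2, \bar a_3 \) have the same type over \( N \) and satisfy \( \bar a_i \ind^*_N B_i \), and put \( r = d(\bar a_i/N) \). By compactness it is enough to find, given finite tuples \( \bar b_i \) from \( B_i \) and a sufficiently large finite closed \( A \subseteq N \), a tuple \( \bar a \) such that
\[
\tp(\bar a/A \bar b_i) = \tp(\bar a_i/A \bar b_i) \text{ for } i = 2,3 \qquad \text{and} \qquad d(\bar a/A \bar b_2 \bar b_3) = r.
\]
Take \( A \) so large that \( d(\bar a_i/A) = r \) and \( d(\bar b_2/A) = d(\bar b_2/N) \). Then
\begin{equation} \label{eq:indep}
d(\bar a_i/A \bar b_i) = d(\bar a_i/A) \qquad \text{and} \qquad d(\bar b_2/A \bar b_3) = d(\bar b_2/A).
\end{equation}
Let \( D_i = \cl(A \bar b_i) \) for \( i = 2,3 \), and let \( D_{23} = \cl(A \bar b_2 \bar b_3) \). By~\eqref{eq:indep}, \eqref{eq:submod} and \( A \leq \MM \), we have \( D_2 \cap D_3 = A \) and \( \cl(A \bar a_i) \cap D_i = A \). Identify \( \cl(A \bar a_2) \) and \( \cl(A \bar a_3) \) with a single space \( D_1 \) through an isomorphism over \( A \) sending \( \bar a_2 \) to \( \bar a_3 \). We can then take copies \( D_{1i} \) of \( \cl(A \bar a_i \bar b_i) \) which, together with \( D_{23} \), overlap as in Lemma~\ref{lem:triangle}. The hypothesis of that lemma on predimensions is just~\eqref{eq:indep}.

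Embed the resulting \( D \) over \( D_{23} \) onto a strong subset of \( \MM \), and let \( \bar a \) be the image of \( \bar a_2 \in D_1 \). The images of \( D_{12} \) and \( D_{13} \) are closed, so \( \bar a \) has the required types. The image of \( D \) is \( \cl(A \bar a \bar b_2 \bar b_3) \), whence
\[
d(\bar a/A \bar b_2 \bar b_3) = \delta(D) - \delta(D_{23}) = \delta(D_1) - \delta(A) = r.
\]

By Fact~\ref{fct:KP}, \( T_\tau \) is simple and each forking extension lowers \( d \) by at least \( \frac{1}{100} \). Since \( d(a) \leq 5 \) for every element \( a \), all \( 1 \)-types have \( \mathrm{SU} \)-rank at most \( 500 \).
\end{proof}

\section{The failure of CM-triviality} \label{sec:ample}

\emph{In this section \( \tau \) is either \( \frac{1}{100} \) or a good irrational.} Let \( t = 200 \tau \) be the cost of an edge, so that \( 2 \leq t < 2.1 \). We need three small configurations:
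\begin{itemize}
\item \( F \) consists of a single flag \( a < b < c \);
\item \( G \) consists of a line \( b \) and two points \( a, a' \) on it;
\item \( H \) consists of three lines and two planes forming a path
\[
b_0 < c_0 > b_1 < c_1 > b_2,
\]
together with a point \( a \) lying below all five of them.
\end{itemize}

\begin{lemma} \label{lem:configurations}
The spaces \( F \), \( G \) and \( H \) belong to \( \K \). Moreover:
\begin{enumerate-(a)}
\item \label{conf-a} every subset of \( F \) is strong in \( F \);
\item \label{conf-b} \( \{ a,b \} \), \( \{ a',b \} \) and \( \{ a,a' \} \) are strong in \( G \);
\item \label{conf-c} the four flags of \( H \) and the set \( E = \{ a,b_0,b_2 \} \) are strong in \( H \).
\end{enumerate-(a)}
\end{lemma}

\begin{proof}
The space \( F \) is sparse and all its subsets are full. The predimensions of the nonempty ones are
\begin{gather*}
\delta(a) = \delta(c) = 3, \qquad \delta(b) = 5, \\
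\delta(ab) = \delta(bc) = 8 - t, \qquad \delta(ac) = 6 - \tau, \qquad \delta(abc) = 11 - 2t.
\end{gather*}
These values exceed \( f(3) \) and increase strictly along inclusions. So \( F \in \K \), and~\ref{conf-a} holds.

The space \( G \) is the free amalgam of \( \{ a,b \} \) and \( \{ a',b \} \) over \( \{ b \} \), so by Corollary~\ref{cor:AP} it belongs to \( \K \) and these two sets are strong in it. The set \( \{ a,a' \} \) is full, and its predimension \( 6 \) is less than \( \delta(G) = 11 - 2t \). This proves~\ref{conf-b}.

The space \( H \) is obtained from the flag \( a < b_0 < c_0 \) by freely amalgamating three further flags, successively over \( \{ a,c_0 \} \), \( \{ a,b_1 \} \) and \( \{ a,c_1 \} \). By~\ref{conf-a} and Corollary~\ref{cor:AP}, \( H \in \K \) and its flags are strong. Each of \( c_0, b_1, c_1 \) has exactly one neighbour in \( E \), so \( E \) is full. Let \( S \subseteq \{ c_0,b_1,c_1 \} \) be nonempty, and let \( j \leq 2 \) be the number of planes in it. Each long pair of \( E \cup S \) has \( b_0 \) or \( b_2 \) in between, so \( \sigma(E \cup S) \geq 0 = \sigma(E) \). Therefore
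\[
\delta(E \cup S) - \delta(E) \geq
\begin{cases}
j (3 - t) & \text{if } b_1 \notin S, \\
5 - t + j(3 - 2t) \geq 11 - 5t & \text{if } b_1 \in S.
\end{cases}
\]
Both bounds are positive, hence \( E \leq H \).
\end{proof}

\begin{theorem} \label{thm:ample}
The theory \( T_\tau \) is \( 2 \)-ample. Indeed, every closed flag \( a < b < c \) of \( \MM \) satisfies conditions~\ref{ample1}--\ref{ample4} of Definition~\ref{def:ample}.
\end{theorem}

\begin{proof}
Closed flags exist by the extension property, and all their subsets are closed by Lemma~\ref{lem:configurations}\ref{conf-a}. By Corollary~\ref{cor:dcl}, we may replace \( \acleq \) with \( \dcleq \) for all such subsets.

\ref{ample1} Let \( \xi \in \dcleq(a) \cap \dcleq(b) \), and extend \( \{ a,b \} \) to a closed copy of \( G \). By Lemma~\ref{lem:configurations}\ref{conf-b} there is an automorphism fixing \( b \) and sending \( a \) to \( a' \). It fixes \( \xi \), so \( \xi \in \dcleq(a') \). The set \( \{ a,a' \} \) is closed and is the free amalgam of its two elements, hence \( a \ind a' \) by Proposition~\ref{prop:canonical}. Therefore \( \xi \in \acleq(\emptyset) \).

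\ref{ample2} Let \( \xi \in \dcleq(ab) \cap \dcleq(ac) \), and extend the flag to a closed copy of \( H \) with \( b_0 = b \) and \( c_0 = c \). The flags of \( H \) are closed, so there are automorphisms
\begin{itemize}
\item fixing \( a,c_0 \) and sending \( b_0 \) to \( b_1 \);
\item fixing \( a,b_1 \) and sending \( c_0 \) to \( c_1 \);
\item fixing \( a,c_1 \) and sending \( b_1 \) to \( b_2 \).
\end{itemize}
Applying them in turn, we see that \( \xi \) belongs to \( \dcleq(ab_1) \), to \( \dcleq(ac_1) \), and finally to \( \dcleq(ab_2) \). The set \( \{ a,b_0,b_2 \} \) is closed by Lemma~\ref{lem:configurations}\ref{conf-c}, and it is the free amalgam of \( \{ a,b_0 \} \) and \( \{ a,b_2 \} \) over \( \{ a \} \). Thus \( b_0 \ind_a b_2 \) by Proposition~\ref{prop:canonical}, and \( \xi \in \acleq(a) \).

\ref{ample3} The flag is closed, and it is the free amalgam of \( \{ a,b \} \) and \( \{ b,c \} \) over \( \{ b \} \). So Proposition~\ref{prop:canonical} applies once more.

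\ref{ample4} Let \( (c_i)_{i < \omega} \) be a Morley sequence of the canonical extension of \( \tp(c/\emptyset) \). It is indiscernible, and \( C_k = \{ c_i \mid i < k \} \) is closed with \( \delta(C_k) = 3k \). Suppose that some point \( p \) lies in all the planes of \( C_k \), and let \( Z = C_k \cup \{ p \} \). Since \( C_k \) is full, each line has at most \( 3 \) neighbours in \( Z \). By Lemma~\ref{lem:fill},
\[
3k < \delta(\langle Z \rangle) \leq \delta(Z) = 3k + 3 - \tau k,
\]
whence \( k < 300 \). This shows that the formula ``\( x \) is a point and \( x < c \)'' divides over \( \emptyset \), and it belongs to \( \tp(a/c) \).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For part~\ref{main1} take \( T_\tau \) with \( \tau \) good and irrational, which is possible by Lemma~\ref{lem:good}, and apply Theorems~\ref{thm:categorical}, \ref{thm:stable} and~\ref{thm:ample}. For part~\ref{main2} take \( \tau = \frac{1}{100} \) and use Theorem~\ref{thm:simple} in place of Theorem~\ref{thm:stable}. The last assertion is Remark~\ref{rmk:ample}.
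\end{proof}

\section{Concluding remarks and open problems} \label{sec:open}

\subsection{Higher levels of the hierarchy}

Without \( \omega \)-categoricity, the ample hierarchy is known to be strict~\cite{BMPZ14,Te14}. Our proof of Theorem~\ref{thm:submod} relies on the fact that only lines can lie strictly between two elements, and that an element outside a full set has at most one neighbouring line in it unless it is itself a line. We do not know how to extend it to geometries with more than three kinds of objects.

\begin{question}
Is there, for every \( n \), an \( \omega \)-categorical stable theory which is \( n \)-ample? Is there a single one which is \( n \)-ample for all \( n \)?
\end{question}

\subsection{Finiteness of rank}

By Theorem~\ref{thm:main}\ref{main2}, the hypothesis of CM-triviality in the theorem of Evans and Wagner quoted in the introduction is not automatic. Our example does satisfy the conclusion of that theorem, so it leaves the following well-known problem open, while showing that it cannot be solved by reducing to the CM-trivial case.

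\begin{question}
Does every \( \omega \)-categorical supersimple theory have finite \( \mathrm{SU} \)-rank?
\end{question}

Finally, our supersimple example has been arranged for ease of computation rather than for small rank. It is then natural to ask how far the bound in Theorem~\ref{thm:simple} can be lowered.

\begin{question}
Is there an \( \omega \)-categorical theory of \( \mathrm{SU} \)-rank \( 1 \) which is not CM-trivial?
\end{question}

\end{document}
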